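\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[margin=1.08in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\NS}{\operatorname{NS}}
\newcommand{\CY}{\operatorname{CY}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Kah}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
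\newcommand{\cG}{\mathcal G}
\newcommand{\fM}{\mathfrak M}
\newcommand{\ddc}{dd^{c}}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}

\title{Rigid Nef Classes on Calabi--Yau and Hyperk\"ahler Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fu and Ouyang proved that an isotropic nef class on a K3 surface contains a unique closed positive current exactly when the nearby Ricci-flat metrics collapse to a point. We prove this equivalence for every nef class on every compact Calabi--Yau manifold, in a quantitative form with dimensional constants.

We then determine all rigid nef classes on K3 surfaces. A nonzero isotropic nef class is nonrigid if and only if it lies in the real span of a primitive isotropic sublattice $L$ of rank three with $L^\perp/L\simeq E_8(-1)^{\oplus2}$. This follows from a formula, valid up to a universal factor, for the diameter of an arbitrary Ricci-flat K3 metric in terms of its periods. On any hyperk\"ahler manifold we decide rigidity except when the rational hull of the class is a three-dimensional isotropic subspace, and in that case we show that the answer depends only on the monodromy orbit of the hull. In particular, every irrational isotropic nef class in the real N\'eron--Severi space is rigid.
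\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a compact Calabi--Yau manifold, that is, a compact connected K\"ahler manifold whose real first Chern class vanishes. Each class $\beta$ in the K\"ahler cone $\Kah_X$ contains exactly one Ricci-flat K\"ahler form $\CY(\beta)$ \cite{Yau}, and we write $D(\beta)$ for its diameter. This paper concerns two questions about a nef class $\alpha\in\overline{\Kah_X}$.

The first comes from pluripotential theory. Let $\cP(\alpha)$ be the set of closed positive $(1,1)$-currents in $\alpha$. When is $\alpha$ \emph{rigid}, in the sense that $\cP(\alpha)$ is a single point? Expanding eigenclasses of automorphisms are rigid by work of Cantat \cite{Cantat} and Dinh--Sibony \cite{DS}. Filip--Tosatti \cite{FT} proved rigidity of the irrational isotropic classes on the boundary of the ample cone of a projective K3 surface with Picard number at least three and no $(-2)$-curves. On hyperk\"ahler manifolds with $b_2\ge7$, Sibony--Soldatenkov--Verbitsky \cite{SSV} proved rigidity of the isotropic nef classes that are orthogonal to no nonzero rational class, together with several variants.

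The second question is metric: does $D(\beta)$ tend to zero as $\beta\to\alpha$? Tosatti conjectured that irrational isotropic nef classes on K3 surfaces are always rigid and always give collapse to a point \cite[Conjectures 3.9 and 4.2]{Tosatti}. Fu and Ouyang \cite{FO} showed that the two properties are equivalent on a K3 surface, and that both fail for a class on a Kummer surface. They proved in all dimensions that collapse along $\alpha+t\kappa$ implies rigidity. Their proof of the converse rests on the theory of collapsing hyperk\"ahler four-manifolds \cite{SZ,OT}. They also asked for a classification of the nonrigid irrational classes.

Our first theorem extends their equivalence to all dimensions. Let $\mu$ be the probability measure defined by the Ricci-flat volume forms on $X$. Following \cite{SSV}, we measure the size of $\cP(\alpha)$ by
\[
d(\alpha)=\sup\Bigl\{\int_X|u|\,d\mu\ :\ \ddc u=T_1-T_0,\ \ T_0,T_1\in\cP(\alpha),\ \int_Xu\,d\mu=0\Bigr\}.
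\]

\begin{theorem}\label{thm:equivalence}
There is a constant $C_n$ such that, for every compact Calabi--Yau manifold $X$ of dimension $n$ and every $\beta\in\Kah_X$,
\begin{equation}\label{eq:main-kahler}
C_n^{-1}D(\beta)^2\le d(\beta)\le C_nD(\beta)^2.
\end{equation}
For every nef class $\alpha$ on $X$,
\begin{equation}\label{eq:main-nef}
C_n^{-1}\limsup_{\Kah_X\ni\beta\to\alpha}D(\beta)^2\le d(\alpha)\le C_n\inf_{\kappa\in\Kah_X}D(\alpha+\kappa)^2.
\end{equation}
In particular, the following are equivalent:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\alpha$ is rigid;
\item $D(\beta_i)\to0$ whenever $\beta_i\in\Kah_X$ and $\beta_i\to\alpha$;
\item $D(\alpha+t\kappa)\to0$ as $t\to0^+$ for one K\"ahler class $\kappa$.
\end{enumerate}
\end{theorem}

The upper bounds for $d$ are due to Fu--Ouyang. For the lower bound we perturb the Calabi--Yau volume form by a first eigenfunction and solve the resulting Monge--Amp\`ere equation. No structure theory of collapse is needed.

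We next determine which classes are rigid. The zero class is rigid and big classes are not, so on a K3 surface only nonzero isotropic classes remain. The \emph{rational hull} $W_\alpha$ of $\alpha$ is the smallest subspace of $H^2(X,\Q)$ whose real span contains $\alpha$, and $\alpha$ is \emph{irrational} if $\dim W_\alpha>1$. A subspace or sublattice is \emph{isotropic} if the quadratic form vanishes identically on it. If $L$ is a primitive isotropic sublattice of rank three in the K3 lattice, then $L^\perp/L$ is either $E_8(-1)^{\oplus2}$ or $D_{16}^+(-1)$. Let $\cE$ be the set of those $L$ for which it is $E_8(-1)^{\oplus2}$.

\begin{theorem}\label{thm:k3}
Let $\alpha\ne0$ be a nef class with $\alpha^2=0$ on a K3 surface $X$. Then $\alpha$ is nonrigid if and only if $\alpha\in L_\R$ for some $L\in\cE$. Equivalently, $\alpha$ is nonrigid if and only if $W_\alpha$ is isotropic and either
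\[
\dim W_\alpha\le2
\qquad\text{or}\qquad
W_\alpha\cap H^2(X,\Z)\in\cE .
\]
\end{theorem}

With Theorem~\ref{thm:equivalence}, this gives the exact range of validity of Tosatti's rigidity and collapse conjectures. The example of \cite[Theorem 1.4]{FO} has an isotropic hull of dimension two. The lattices in $\cE$ also underlie the gluing construction of Koike--Uehara \cite{KU}, which produces families of Levi-flat hypersurfaces under a Diophantine hypothesis; see also Lequen \cite{Lequen}. No Diophantine condition enters Theorem~\ref{thm:k3}.

The classification follows from an estimate that holds on the whole moduli space of K3 metrics. For a hyperk\"ahler metric $g$ with K\"ahler forms $\omega_1,\omega_2,\omega_3$, put
\[
\delta(g)=\min_{L\in\cE}\bigl|\det\bigl([\omega_i]\cdot e_j\bigr)_{1\le i,j\le3}\bigr|,
\qquad\text{where $e_1,e_2,e_3$ is a basis of $L$.}
\]

\begin{theorem}\label{thm:diameter}
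There is a universal constant $C$ such that every Ricci-flat K\"ahler metric $g$ on a K3 surface $X$ satisfies
\[
C^{-1}\frac{\Vol(X,g)}{\sqrt{\delta(g)}}\le\diam(X,g)\le C\,\frac{\Vol(X,g)}{\sqrt{\delta(g)}}.
\]
\end{theorem}

The two kinds of rank-three sublattices appear in the Satake compactification of Odaka--Oshima \cite{OO}, which describes the limits of K3 metrics after rescaling to unit diameter \cite{OT}. Theorem~\ref{thm:diameter} determines the scale. Its proof is independent of those results.

Most of the classification holds for all hyperk\"ahler manifolds, with the Beauville--Bogomolov--Fujiki form $q$ in place of the intersection form.

\begin{theorem}\label{thm:hk}
Let $X$ be a compact irreducible hyperk\"ahler manifold, and let $\alpha\ne0$ be a nef class with $q(\alpha)=0$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $W_\alpha$ is not isotropic, then $\alpha$ is rigid.
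\item If $W_\alpha$ is isotropic of dimension one or two, then $\alpha$ is nonrigid.
\item Suppose that $W_\alpha$ is isotropic of dimension three. If a parallel transport operator carries $W_\alpha$ to the hull of a nef class $\alpha'$ on a deformation of $X$, then $\alpha'$ is rigid if and only if $\alpha$ is. There are only finitely many monodromy orbits of such subspaces.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:NS}
On a compact irreducible hyperk\"ahler manifold $X$, a nonzero isotropic nef class in $\NS(X)_\R$ is rigid if and only if it is irrational. Among all isotropic nef rays in $H^{1,1}(X,\R)$, at most countably many are nonrigid.
\end{corollary}

Part (a) requires no assumption on $b_2$, on the Picard number, or on the walls of the K\"ahler cone. It contains the rigidity theorems for hyperk\"ahler manifolds in \cite{FT,SSV} and \cite[Theorem 1.5]{FO}, though not their statements about regularity of potentials. Part (b) uses the diameter estimate of Li--Tosatti \cite{LT}. Its one-dimensional case also follows from the recent proofs of the hyperk\"ahler SYZ conjecture \cite{EM,OpenAI}, which we do not use.

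In case (c) we list the rigid orbits only for K3 surfaces. In higher dimensions no criterion in terms of the Hodge lattice and the class alone is possible: Proposition~\ref{prop:kummer-n} gives a Hodge isometry between generalized Kummer manifolds that sends a nonrigid nef class to a rigid one.

The last three theorems come from one observation. The function $d$ is monotone in the class, so by \eqref{eq:main-kahler} the diameter is monotone up to a constant. Combined with hyperk\"ahler rotation, this compares the diameters of any two deformation equivalent hyperk\"ahler metrics (Proposition~\ref{prop:comparison}). Reduction theory then leaves only a few model degenerations to be computed.

\section*{Declaration of AI use}
This paper was written by an AI system.

\section{Background and conventions}\label{sec:background}

We write $A\asymp B$ when $A/B$ is bounded above and below by positive constants, or when both sides vanish.

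\subsection{Positive currents}

We use $\ddc=i\partial\bar\partial$ and $\Delta_\omega u=\operatorname{tr}_\omega\ddc u$. The logarithm of the ratio of two Ricci-flat volume forms on $X$ is pluriharmonic, hence constant. Thus $\mu=\omega^n/\int_X\omega^n$ is the same for all Ricci-flat K\"ahler forms $\omega$. The definition of $d$ makes sense for every pseudoeffective class.

\begin{lemma}\label{lem:d}
Let $\alpha$ and $\gamma$ be pseudoeffective classes.
\begin{enumerate}
\item $d(\alpha)=0$ if and only if $\alpha$ is rigid, and $d(t\alpha)=t\,d(\alpha)$ for $t>0$.
\item $d(\alpha)\le d(\alpha+\gamma)$.
\item $d$ is upper semicontinuous on the pseudoeffective cone.
\end{enumerate}
In particular, $d(\alpha+t\kappa)\to d(\alpha)$ as $t\to0^+$ for every $\kappa\in\Kah_X$.
\end{lemma}

\begin{proof}
Statements (1) and (3) are in \cite[Section 3]{SSV}. The first is immediate. For the third, choose smooth representatives $\theta_i\to\theta$ of a convergent sequence of classes. Any sequence of $\theta_i$-psh functions of mean zero has a subsequence converging in $L^1$ to a $\theta$-psh function, which gives the claim. For (2), add one fixed current of $\cP(\gamma)$ to both $T_0$ and $T_1$.
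\end{proof}

\subsection{Hyperk\"ahler manifolds: periods and Torelli}

A \emph{hyperk\"ahler manifold} is here a simply connected compact K\"ahler manifold $X$ such that $H^0(X,\Omega_X^2)$ is spanned by a symplectic form $\sigma$. K3 surfaces are included. Put $\Lambda=H^2(X,\Z)$ and $V=\Lambda_\R$. The form $q$ has signature $(3,b_2-3)$, and we use the same letter for its bilinear form.

Let $\fM$ be the connected component of the moduli space of $\Lambda$-marked hyperk\"ahler manifolds that contains $X$. We omit markings from the notation. The period of $Y\in\fM$ is the oriented positive two-plane $H_Y=\langle\re\sigma,\im\sigma\rangle$, and $H^{1,1}(Y,\R)=H_Y^\perp$ is Lorentzian. A positive two-plane $H$ is \emph{generic} if $H^\perp\cap\Lambda=0$.

A \emph{marked pair} $(Y,u)$ consists of $Y\in\fM$ and $u\in\Kah_Y$ with $q(u)=1$. It has a positive three-plane $P(Y,u)=H_Y\oplus\R u$, and its Ricci-flat metric has a diameter $D(Y,u)$.

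\begin{theorem}\label{thm:torelli}
The following statements hold.
\begin{enumerate}
\item Every oriented positive two-plane $H$ equals $H_Y$ for some $Y\in\fM$. If $H$ is generic, then $Y$ is unique and $\Kah_Y$ is a connected component of $\{x\in H^\perp:q(x)>0\}$.
\item The monodromy group $\Gamma\subset O(\Lambda)$, which is the stabilizer of $\fM$, has finite index.
\item For a marked pair $(Y,u)$ and an oriented two-plane $H\subset P(Y,u)$, there is a marked pair $(Y',u')$ with $H_{Y'}=H$ that has the same three-plane and the same Riemannian metric.
\item For a marked pair $(Y,u)$ and $g\in O(V)$ close to the identity, there is a marked pair $(Y_g,gu)$ with $H_{Y_g}=gH_Y$, and $D(Y_g,gu)\to D(Y,u)$ as $g\to1$.
\end{enumerate}
\end{theorem}

Statements (1) and (2) are due to Huybrechts \cite{Huy} and Verbitsky \cite{Ver}; see the survey \cite{Markman}. Statement (3) is hyperk\"ahler rotation. Statement (4) follows from the local Torelli theorem, the stability of K\"ahler classes, and the implicit function theorem for the Monge--Amp\`ere equation.

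\subsection{Positive three-planes and isotropic sublattices}

Let $\cG$ be the space of positive three-planes in $V$. We extend $q$ to exterior powers by
\[
q(x_1\wedge\dots\wedge x_k,\ y_1\wedge\dots\wedge y_k)=\det\bigl(q(x_i,y_j)\bigr).
\]
For $P\in\cG$, let $\xi_P\in\bigwedge^3V$ be the wedge product of an orthonormal basis of $P$. Define $\xi_Y\in\bigwedge^2V$ from $H_Y$ in the same way. For a primitive isotropic sublattice $L$ of rank $k$, let $w_L\in\bigwedge^k\Lambda$ be the wedge product of a basis, with $w_0=1$. The signs of these elements will not matter.

The \emph{Hodge norm} of $P$ is $|x|_P^2=q(\pr_Px)-q(\pr_{P^\perp}x)$, and it induces norms on exterior powers. For isotropic $x$ it equals $2q(\pr_Px)$. Hence
\begin{equation}\label{eq:rank-three}
|w_L|_P=2^{3/2}|q(\xi_P,w_L)|\qquad\text{if $L$ has rank three.}
\end{equation}

\begin{lemma}\label{lem:axes}
Any $P,P'\in\cG$ have orthonormal bases $(p_j)$ and $(p_j')$ with $q(p_i,p_j')=c_j\delta_{ij}$ and $c_j\ge1$. In particular, $|q(\xi_P,\xi_{P'})|=c_1c_2c_3\ge1$.
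\end{lemma}

\begin{proof}
Take the singular value decomposition of $\pr_P:P'\to P$. This map does not decrease $q$, because $P^\perp$ is negative definite.
\end{proof}

Let $k\le3$ be the largest rank of an isotropic sublattice of $\Lambda$. A \emph{frame} is a collection $e_1,\dots,e_k,f_1,\dots,f_k\in V$ with
\[
q(e_i,e_j)=q(f_i,f_j)=0,\qquad q(e_i,f_j)=\delta_{ij}.
\]
For $r\in\R^k$, let $a(r)$ be the isometry that multiplies $e_j$ by $\exp(r_j)$ and $f_j$ by $\exp(-r_j)$, and is the identity on the orthogonal complement of the frame.

\begin{theorem}[Reduction theory]\label{thm:reduction}
A subgroup $\Gamma'\subset O(\Lambda)$ of finite index has finitely many orbits on flags $W^1\subset\dots\subset W^k$ of rational isotropic subspaces with $\dim W^j=j$. Choose one flag in each orbit, and for it a rational frame with $W^j=\langle e_1,\dots,e_j\rangle$. Then there is a compact set $\mathcal C\subset\cG$ such that every $P\in\cG$ has the form
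\[
P=\gamma\,a(r)P_0,\qquad\gamma\in\Gamma',\quad r\in\R^k,\quad P_0\in\mathcal C,
\]
where $a(r)$ belongs to one of the chosen frames.
\end{theorem}

This is the covering of the orthogonal group by arithmetic translates of Siegel sets, combined with the fact that a Siegel set lies in the product of its split torus with a compact set \cite[\S\S12--15]{Borel69}.

\section{Rigidity is equivalent to point collapse}\label{sec:equivalence}

In this section $X$ is any compact Calabi--Yau manifold of dimension $n$. Fix $\beta\in\Kah_X$ and put $\omega=\CY(\beta)$, $\Delta=\Delta_\omega$ and $D=D(\beta)$. The positive constants $c_n,C_n$ depend only on $n$ and may change from line to line.

We first recall the upper bound, which is a case of \cite[Proposition 4.1]{FO}.

\begin{proposition}\label{prop:upper}
One has $d(\beta)\le C_nD^2$.
\end{proposition}

\begin{proof}
Let $G$ be the mean-zero Green function of $-\Delta$ with respect to $\mu$. Since $\omega$ is Ricci-flat, $G\ge-A$ with $A=C_nD^2$ \cite[Theorem 3.2]{BM}. If $\omega+\ddc\varphi\ge0$ and $\int\varphi\,d\mu=0$, then $-\Delta\varphi\le n$ as distributions. For almost every $x$ we obtain
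\[
\varphi(x)=\int_X\bigl(G(x,\cdot)+A\bigr)(-\Delta\varphi)\,d\mu\le nA.
\]
Thus $\int|\varphi|\,d\mu=2\int\max(\varphi,0)\,d\mu\le2nA$, and $d(\beta)\le4nA$.
\end{proof}

\begin{proposition}\label{prop:lower}
There is a K\"ahler form $\omega+\ddc\varphi$ with $\int\varphi\,d\mu=0$ and $\int|\varphi|\,d\mu\ge c_nD^2$. In particular, $d(\beta)\ge c_nD^2$.
\end{proposition}

\begin{proof}
Let $\lambda$ be the first positive eigenvalue of $-\Delta$, and let $f$ be an eigenfunction with $\sup|f|=1$. As the Ricci curvature vanishes, Cheng's estimate \cite{Cheng} and the Li--Yau gradient estimate \cite{LY} give
\[
\lambda\le C_nD^{-2},\qquad|\nabla f|\le C_n\sqrt\lambda\le C_nD^{-1}.
\]
Hence $|f|\ge1/2$ on a ball of radius $c_nD$. By Bishop--Gromov comparison,
\begin{equation}\label{eq:L2}
\int_Xf^2\,d\mu\ge c_n.
\end{equation}

Since $\int f\,d\mu=0$, Yau's theorem provides a K\"ahler form $\omega+\ddc\varphi$ with
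\[
(\omega+\ddc\varphi)^n=(1+f/4)\,\omega^n,\qquad\int_X\varphi\,d\mu=0.
\]
The arithmetic--geometric mean inequality gives $n+\Delta\varphi\ge n(1+f/4)^{1/n}$. For $|x|\le1/2$ one has $n(1+x)^{1/n}\ge n+\log(1+x)\ge n+x-x^2$. Therefore
\[
\Delta\varphi\ge\frac f4-\frac{f^2}{16}.
\]
Multiply by $1+f$, which takes values in $[0,2]$, and integrate. Both $\Delta\varphi$ and $f$ have mean zero, so
\[
\int_Xf\,\Delta\varphi\,d\mu\ge\frac14\int_Xf^2\,d\mu-\frac1{16}\int_X(1+f)f^2\,d\mu\ge\frac18\int_Xf^2\,d\mu.
\]
The left side equals $-\lambda\int f\varphi\,d\mu$, which is at most $\lambda\int|\varphi|\,d\mu$. Now use \eqref{eq:L2} and the bound on $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equivalence}]
The two propositions give \eqref{eq:main-kahler}. For nef $\alpha$ and $\kappa\in\Kah_X$, Lemma~\ref{lem:d} then gives
\[
\limsup_{\beta\to\alpha}D(\beta)^2\le C_n\limsup_{\beta\to\alpha}d(\beta)\le C_nd(\alpha),
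\qquad
d(\alpha)\le d(\alpha+\kappa)\le C_nD(\alpha+\kappa)^2.
\]
This is \eqref{eq:main-nef}. Its first inequality shows that (i) implies (ii), and its second that (iii) implies (i). Finally, (iii) is a special case of (ii).
\end{proof}

\begin{corollary}\label{cor:monotone}
If $\beta,\beta'\in\Kah_X$, $t>0$, and $t\beta-\beta'$ is pseudoeffective, then
\[
D(\beta')^2\le C_n\,t\,D(\beta)^2.
\]
\end{corollary}

\begin{proof}
Lemma~\ref{lem:d} gives $d(\beta')\le t\,d(\beta)$. Apply \eqref{eq:main-kahler} to both sides.
\end{proof}

\section{Marked period comparison}\label{sec:comparison}

From now on $X$ is hyperk\"ahler. In this section we remove the requirement in Corollary~\ref{cor:monotone} that both metrics be K\"ahler for the same complex structure.

\subsection{The comparison inequality}

\begin{proposition}\label{prop:comparison}
Let $(Y,u)$ and $(Y',u')$ be marked pairs with three-planes $P$ and $P'$. Then
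\[
D(Y',u')^2\le C\,|q(\xi_P,\xi_{P'})|\,D(Y,u)^2,
\]
where $C$ depends only on the dimension.
\end{proposition}

\begin{proof}
Take the bases of Lemma~\ref{lem:axes} and replace the vectors $p_j$ by $p_j'$ one at a time. This gives positive three-planes
\[
P_0=P,\qquad P_1=\langle p_1',p_2,p_3\rangle,\qquad P_2=\langle p_1',p_2',p_3\rangle,\qquad P_3=P',
\]
and positive two-planes
\[
H_1=\langle p_2,p_3\rangle,\qquad H_2=\langle p_1',p_3\rangle,\qquad H_3=\langle p_1',p_2'\rangle.
\]
We have orthogonal decompositions $P_{j-1}=H_j\oplus\R p_j$ and $P_j=H_j\oplus\R p_j'$.

We may assume that $H_1,H_2,H_3$ are generic. Indeed, the three planes $gH_j$ are generic for $g$ outside a countable union of proper analytic subsets of the identity component of $O(V)$. Applying the same $g$ to both pairs preserves $q(\xi_P,\xi_{P'})$, and Theorem~\ref{thm:torelli}(4) allows us to let $g\to1$.

Suppose that a marked pair with three-plane $P_{j-1}$ is given. By Theorem~\ref{thm:torelli}(3), its metric is also the metric of a pair $(Z_j,\epsilon p_j)$ with $H_{Z_j}=H_j$ and $\epsilon=\pm1$. The vectors $p_j'$ and $2c_jp_j-p_j'$ lie in $H_j^\perp$. Both have square one and have pairing $c_j>0$ with $p_j$. By Theorem~\ref{thm:torelli}(1), the classes $\epsilon p_j'$ and $\epsilon(2c_jp_j-p_j')$ are therefore K\"ahler on $Z_j$. Corollary~\ref{cor:monotone} gives
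\[
D(Z_j,\epsilon p_j')^2\le Cc_j\,D(Z_j,\epsilon p_j)^2,
\]
and the new pair $(Z_j,\epsilon p_j')$ has three-plane $P_j$.

Start from $(Y,u)$ and do this for $j=1,2,3$. We reach a pair with period $H_3$ and three-plane $P'$ whose squared diameter is at most $Cc_1c_2c_3D(Y,u)^2$. Now rotate $(Y',u')$ to the same oriented plane $H_3$. Since $H_3$ is generic, the resulting marked manifold is $Z_3$. Only one unit vector of $P'\cap H_3^\perp$ is K\"ahler on $Z_3$, so the two pairs coincide.
\end{proof}

\subsection{A function on trivectors}

The following function contains both the diameters of the metrics and the numbers $d(\alpha)$.

\begin{definition}
For $\eta\in\bigwedge^3V$, put
\[
m(\eta)=\inf_{(Y,u)}D(Y,u)^2\,\bigl|q(\xi_{P(Y,u)},\eta)\bigr|,
\]
where the infimum is over all marked pairs.
\end{definition}

\begin{proposition}\label{prop:m}
The function $m$ has the following properties.
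\begin{enumerate}
\item It is upper semicontinuous, $\Gamma$-invariant, and bounded above by a norm. Moreover, $m(t\eta)=|t|\,m(\eta)$ for $t\in\R$.
\item $m(\xi_{P(Y,u)})\asymp D(Y,u)^2$ for all marked pairs.
\item $m(\eta)\le C\,m(\xi_P)\,|q(\xi_P,\eta)|$ for all $P\in\cG$ and $\eta\in\bigwedge^3V$.
\item $m(\xi_Y\wedge\alpha)\asymp d(\alpha)$ for all $Y\in\fM$ and all nef classes $\alpha$ on $Y$.
\end{enumerate}
The constants in \textup{(2)--(4)} depend only on the dimension.
\end{proposition}

\begin{proof}
The function $m$ is an infimum of absolute values of linear forms, and $\Gamma$ permutes the marked pairs without changing the metrics. This proves (1). In (2), one inequality follows from the definition and the other is Proposition~\ref{prop:comparison}.

If $P$ comes from a marked pair, then (3) follows from the definition and (2). By Theorem~\ref{thm:torelli}(1), every $P$ that contains a generic two-plane comes from a marked pair. Such $P$ are dense in $\cG$, so upper semicontinuity gives (3) in general.

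For a K\"ahler class $\beta$ on $Y$, put $u=\beta/\sqrt{q(\beta)}$. Homogeneity, (2) and \eqref{eq:main-kahler} give
\[
m(\xi_Y\wedge\beta)\asymp\sqrt{q(\beta)}\,D(Y,u)^2=D(\beta)^2\asymp d(\beta).
\]
Now let $\beta=\alpha+t\kappa$ with $\kappa\in\Kah_Y$. By Lemma~\ref{lem:axes}, each linear form $x\mapsto q(\xi_P,\xi_Y\wedge x)$ has no zero on $\Kah_Y$, so it has constant sign there. Hence $m(\xi_Y\wedge\beta)\ge m(\xi_Y\wedge\alpha)$. With upper semicontinuity, this shows that $m(\xi_Y\wedge\beta)\to m(\xi_Y\wedge\alpha)$ as $t\to0^+$. Since also $d(\beta)\to d(\alpha)$, we obtain (4).
\end{proof}

\section{Nonrigid classes have isotropic hull}\label{sec:hull}

\subsection{The ray of period planes}

Fix a nef class $\alpha\ne0$ on $X$ with $q(\alpha)=0$, and a K\"ahler class $\kappa$. The plane $\langle\alpha,\kappa\rangle$ is hyperbolic. Let $\alpha^*$ be its isotropic vector with $q(\alpha,\alpha^*)=1/2$. For $s\ge1$, put
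\[
u_s=s\alpha+s^{-1}\alpha^*,\qquad P_s=H_X\oplus\R u_s.
\]
Then $q(u_s)=1$. Since $\alpha$ is orthogonal to $H_X$ and $q(u_s,\alpha)=1/(2s)$, we have
\begin{equation}\label{eq:pairing}
|q(\xi_{P_s},\alpha\wedge x\wedge y)|=\frac1{2s}\,|q(\xi_X,x\wedge y)|\qquad(x,y\in V).
\end{equation}

\begin{lemma}\label{lem:rate}
If $\alpha$ is nonrigid, then $m(\xi_{P_s})\ge cs$ for some $c>0$ and all large $s$. If $\alpha$ is rigid, then $m(\xi_{P_s})=o(s)$. In particular, $\alpha$ is nonrigid whenever $m(\alpha\wedge x\wedge y)>0$ for some $x,y\in V$.
\end{lemma}

\begin{proof}
For large $s$, the class $u_s/s$ equals $b(\alpha+t\kappa)$ with $b,t>0$, where $b\to1$ and $t\to0$ as $s\to\infty$. By Proposition~\ref{prop:m}(4) and Lemma~\ref{lem:d},
\[
s^{-1}m(\xi_{P_s})\asymp d(u_s/s)\longrightarrow d(\alpha).
\]
This proves the first two assertions. For the last, Proposition~\ref{prop:m}(3) and \eqref{eq:pairing} give $m(\alpha\wedge x\wedge y)\le Cs^{-1}m(\xi_{P_s})$ with $C$ independent of $s$.
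\end{proof}

The next lemma extends \cite[Lemma 5.3]{FO} from isotropic vectors to isotropic sublattices. The idea of comparing Hodge norms by a boost is taken from there.

\begin{lemma}\label{lem:boost}
Let $s_i\to\infty$, and let $L_i$ be primitive isotropic sublattices of the same rank $k$ such that $|w_{L_i}|_{P_{s_i}}\le C/s_i$. Then $\alpha\in(L_i)_\R$ for infinitely many $i$.
\end{lemma}

\begin{proof}
Let $B_s$ be the isometry that multiplies $\alpha$ by $s$ and $\alpha^*$ by $s^{-1}$, and fixes $N=\langle\alpha,\alpha^*\rangle^\perp$ pointwise. Then $P_s=B_sP_1$. The decomposition $V=\R\alpha\oplus N\oplus\R\alpha^*$ is orthogonal for $|\cdot|_{P_1}$. On $\bigwedge^kV$, the eigenvalues of $B_s$ are among $s,1,s^{-1}$. Write $w=w_++w_0+w_-$ accordingly, so that $w_+\in\alpha\wedge\bigwedge^{k-1}N$. Then
\[
|w|_{P_s}^2=|B_s^{-1}w|_{P_1}^2=s^{-2}|w_+|_{P_1}^2+|w_0|_{P_1}^2+s^2|w_-|_{P_1}^2.
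\]
The hypothesis therefore implies $|w_{L_i}|_{P_1}\le C$. Only finitely many elements of $\bigwedge^k\Lambda$ satisfy this bound, so $L_i=L$ is constant along a subsequence. Letting $s_i\to\infty$ in the same formula shows that $w_L=(w_L)_+$. Thus $\alpha\wedge w_L=0$, which means that $\alpha\in L_\R$.
\end{proof}

\subsection{The diameter upper bound}

\begin{proposition}\label{prop:hk-upper}
There is a constant $C$, depending only on $\fM$, with the following property. For every $P\in\cG$ there is a primitive isotropic sublattice $L$ of maximal rank such that
\[
m(\xi_P)\,|w_L|_P\le C.
\]
\end{proposition}

\begin{proof}
Write $P=\gamma a(r)P_0$ as in Theorem~\ref{thm:reduction}, with $\Gamma'=\Gamma$. Exchanging $e_j$ and $f_j$ when $r_j<0$, we may assume that all $r_j\ge0$. Only finitely many frames occur. Put $R=\exp(r_1+\dots+r_k)$.

On $\bigwedge^3V$, the operator $a(r)$ is diagonal in a basis that depends only on the frame, and its eigenvalues are at most $R$. By Proposition~\ref{prop:m}(1) and the compactness of $\mathcal C$,
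\[
m(\xi_P)=m\bigl(a(r)\xi_{P_0}\bigr)\le CR.
\]
Let $L_0=\langle e_1,\dots,e_k\rangle_\Q\cap\Lambda$ and $L=\gamma L_0$. Since $a(r)w_{L_0}=Rw_{L_0}$, we have
\[
|w_L|_P=R^{-1}|w_{L_0}|_{P_0}\le CR^{-1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hk}\textup{(a)}]
Suppose that $\alpha$ is nonrigid. For large $s$, Lemma~\ref{lem:rate} and Proposition~\ref{prop:hk-upper} give primitive isotropic sublattices $L_s$ of maximal rank with $|w_{L_s}|_{P_s}\le C/s$. By Lemma~\ref{lem:boost}, $\alpha$ lies in the real span of one of them. Hence $W_\alpha$ is isotropic.
\end{proof}

\section{The classification on K3 surfaces}\label{sec:k3}

In this section $\Lambda=U^{\oplus3}\oplus E_8(-1)^{\oplus2}$, where $U$ is the hyperbolic plane. The moduli space of marked K3 surfaces has two components, which are exchanged by $-1\in O(\Lambda)$ \cite[Chapter 7]{HuyK3}. Therefore $m$ is invariant under all of $O(\Lambda)$, and Proposition~\ref{prop:m} applies with any marking.

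Since $\Lambda$ is even and unimodular, a basis of a primitive isotropic sublattice $L$ of rank $j$ extends to standard bases of $j$ hyperbolic planes. This gives a splitting
\begin{equation}\label{eq:splitting}
\Lambda\simeq U^{\oplus j}\oplus L^\perp/L.
\end{equation}
For $j=3$, the last summand is one of the two even unimodular negative definite lattices of rank $16$. Hence $\cE$ is one $O(\Lambda)$-orbit, and there are exactly two orbits of flags in Theorem~\ref{thm:reduction}. They are distinguished by whether the largest member of the flag is spanned by a lattice in $\cE$.

\subsection{Kummer surfaces}

Let $\T=\R^4/\Z^4$, oriented by its coordinates $x_1,\dots,x_4$, and write $dx_{ij}=dx_i\wedge dx_j$. Let $A$ be the group of all $a=(a_1,\dots,a_4)\in\R_{>0}^4$ with $a_1a_2a_3a_4=1$. For $a\in A$, give $\T$ the complex coordinates
\[
z_1=a_1x_1+ia_2x_2,\qquad z_2=a_3x_3+ia_4x_4
\]
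and the flat K\"ahler form $\omega_a=a_1a_2\,dx_{12}+a_3a_4\,dx_{34}$. Let $X_a$ be the associated Kummer surface. Thus $p:\widetilde\T\to\T$ is the blow-up of the sixteen points of $\T[2]$, and $\pi:\widetilde\T\to X_a$ is the quotient by $-1$.

We mark the surfaces $X_a$ continuously in $a$. The map $\iota=\pi_*p^*:H^2(\T,\Z)\to\Lambda$ is then independent of $a$. It is a primitive embedding of Hodge structures with $q(\iota x,\iota y)=2\,x\cdot y$. The orthogonal complement of its image is spanned over $\Q$ by the sixteen exceptional curves $E_x$, $x\in\T[2]$; see \cite[Chapter VIII]{BHPV}.

Let $a\in A$ act on $V$ by multiplying $\iota dx_{ij}$ by $a_ia_j$ and fixing each $E_x$. Let $P_*$ be the three-plane with orthonormal basis
\[
\tfrac12\iota(dx_{12}+dx_{34}),\qquad\tfrac12\iota(dx_{13}+dx_{42}),\qquad\tfrac12\iota(dx_{14}+dx_{23}).
\]
The class $\beta_a=\iota[\omega_a]$ is nef on $X_a$ and has square $4$, and $H_{X_a}\oplus\R\beta_a=aP_*$.

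\begin{lemma}\label{lem:kummer}
Uniformly for $a\in A$, one has $m(\xi_{aP_*})\asymp\max_ja_j^2$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:m}(4), it suffices to show that $d(\beta_a)\asymp\max_ja_j^2$. The measure $\mu$ on $X_a$ is the image of Haar measure under $\pi\circ p^{-1}$.

The map $T\mapsto p_*\pi^*T$ sends $\cP(\beta_a)$ into $\cP(2[\omega_a])$, and it acts on potentials of differences by composition with $\pi\circ p^{-1}$. Proposition~\ref{prop:upper} on the torus therefore gives
\[
d(\beta_a)\le2d([\omega_a])\le C\diam(\T,\omega_a)^2\le C\max_ja_j^2.
\]

Conversely, there is a numerical constant $c>0$ such that each function $\varphi=ca_j^2\cos(2\pi x_j)$ satisfies $\omega_a+\ddc\varphi\ge0$. This function is even, so it induces a bounded function $\bar\varphi$ on $X_a$, of mean zero. The currents $\pi_*p^*\omega_a$ and $\pi_*p^*(\omega_a+\ddc\varphi)$ belong to $\cP(\beta_a)$ and differ by $2\ddc\bar\varphi$. Hence $d(\beta_a)\ge ca_j^2$.
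\end{proof}

\subsection{The two kinds of isotropic sublattices}

Consider the following primitive isotropic sublattices of rank three:
\[
L_j=\iota\langle dx_{ji}:i\ne j\rangle_\Z\quad(1\le j\le4),\qquad L'=\iota\langle dx_{12},dx_{13},dx_{23}\rangle_\Z.
\]
The action of $A$ on their trivectors is
\begin{equation}\label{eq:weights}
a\,w_{L_j}=a_j^2\,w_{L_j},\qquad a\,w_{L'}=a_4^{-2}\,w_{L'}.
\end{equation}

\begin{lemma}\label{lem:types}
The lattices $L_j$ belong to $\cE$, and $L'$ does not. The number $m(w_L)$ is positive and is the same for all $L\in\cE$.
\end{lemma}

\begin{proof}
By symmetry, it is enough to treat $L_1$. Orthogonal projection identifies $L_1^\perp/L_1$ with a lattice in the rational span of the curves $E_x$, and this lattice contains every $E_x$.

For $c\in\{0,\frac12\}$, the eight points of $\T[2]$ with $x_1=c$ form an affine space of dimension three over $\mathbb F_2$. Every affine plane $\Pi$ in it equals $S\cap\T[2]$ for a translate $S\subset\{x_1=c\}$ of a two-dimensional subtorus. The Poincar\'e dual $[S]$ satisfies $\iota[S]\in L_1$. Moreover,
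\[
\frac12\Bigl(\iota[S]-\sum_{x\in\Pi}E_x\Bigr)\in\Lambda.
\]
Indeed, after deforming the complex structure so that $S$ is an elliptic curve, this is the class of the rational curve $S/\{\pm1\}$ on the Kummer surface. It is orthogonal to $L_1$, so $L_1^\perp/L_1$ contains $\frac12\sum_{x\in\Pi}E_x$.

For each $c$, these half-sums and the eight curves generate a copy of $E_8(-1)$, by the construction of $E_8$ from the extended Hamming code \cite[Chapter 7]{CS}. The two copies are orthogonal. Their sum is unimodular of rank $16$, so it is all of $L_1^\perp/L_1$. Thus $L_1\in\cE$.

Next take $a=(s^3,s^{-1},s^{-1},s^{-1})$ and let $s\to\infty$. The explicit basis of $P_*$ shows that $s^{-6}\xi_{aP_*}\to\pm w_{L_1}/8$. Lemma~\ref{lem:kummer} and upper semicontinuity give $m(w_{L_1})>0$. By invariance, $m(w_L)=m(w_{L_1})$ for every $L\in\cE$.

Finally, take $a=(s,s,s,s^{-3})$. Proposition~\ref{prop:m}(3), Lemma~\ref{lem:kummer} and \eqref{eq:weights} give $m(w_{L'})\le Cs^2s^{-6}$ for all $s\ge1$. Hence $m(w_{L'})=0$, and $L'\notin\cE$.
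\end{proof}

\subsection{The diameter formula and its consequences}

\begin{proof}[Proof of Theorem~\ref{thm:diameter}]
We show that, uniformly for $P\in\cG$,
\begin{equation}\label{eq:k3-formula}
m(\xi_P)\,\min_{L\in\cE}|q(\xi_P,w_L)|\asymp1.
\end{equation}
The minimum exists by \eqref{eq:rank-three} and the discreteness of $\bigwedge^3\Lambda$. The lower bound in \eqref{eq:k3-formula} follows from Lemma~\ref{lem:types} and Proposition~\ref{prop:m}(3).

For the upper bound, consider the rational frame
\[
(e_1,e_2,e_3)=\iota(dx_{12},dx_{13},dx_{14}),\qquad(f_1,f_2,f_3)=\tfrac12\iota(dx_{34},dx_{42},dx_{23}),
\]
and the frame obtained from it by exchanging $e_3$ and $f_3$. The flags of these frames end in $(L_1)_\Q$ and $L'_\Q$. By Lemma~\ref{lem:types}, they represent the two $O(\Lambda)$-orbits. For both frames, the group of all $a(r)$ is $A$. Theorem~\ref{thm:reduction} therefore gives
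\[
P=\gamma aP_0,\qquad\gamma\in O(\Lambda),\quad a\in A,\quad P_0\in\mathcal C.
\]
Choose $j$ with $a_j$ maximal. Proposition~\ref{prop:m}(3) and Lemma~\ref{lem:kummer} yield
\[
m(\xi_P)=m(a\xi_{P_0})\le C\,m(\xi_{aP_*})\,|q(\xi_{P_*},\xi_{P_0})|\le Ca_j^2.
\]
For $L=\gamma L_j\in\cE$, equation \eqref{eq:weights} gives
\[
|q(\xi_P,w_L)|=a_j^{-2}|q(\xi_{P_0},w_{L_j})|\le Ca_j^{-2}.
\]
This proves \eqref{eq:k3-formula}.

Now let $g$ have volume $v$. The classes $[\omega_i]/\sqrt{2v}$ form an orthonormal basis of a three-plane $P$. The minimum in \eqref{eq:k3-formula} equals $(2v)^{-3/2}\delta(g)$, and Proposition~\ref{prop:m}(2) gives $m(\xi_P)\asymp(2v)^{-1/2}\diam(X,g)^2$. Hence $\diam(X,g)^2\,\delta(g)\asymp v^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:k3}]
If $\alpha\in L_\R$ with $L\in\cE$, then $w_L=\alpha\wedge x\wedge y$ for some $x,y\in V$. Lemmas~\ref{lem:types} and~\ref{lem:rate} show that $\alpha$ is nonrigid. Conversely, let $\alpha$ be nonrigid. For large $s$, Lemma~\ref{lem:rate}, \eqref{eq:k3-formula} and \eqref{eq:rank-three} give $L_s\in\cE$ with $|w_{L_s}|_{P_s}\le C/s$. By Lemma~\ref{lem:boost}, $\alpha$ lies in the real span of a member of $\cE$.

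For the second formulation, we must check that every primitive isotropic sublattice $L$ of rank $j\le2$ lies in a member of $\cE$. In \eqref{eq:splitting}, the lattice $L^\perp/L$ is then even, unimodular and indefinite. It is therefore isomorphic to $U^{\oplus(3-j)}\oplus E_8(-1)^{\oplus2}$. Adding to $L$ a standard isotropic generator of each of these $3-j$ hyperbolic planes produces a member of $\cE$.
\end{proof}

\begin{remark}
For dimension reasons, $L_\R$ meets $H^{1,1}(X,\R)$ in a line for every $L\in\cE$. If $X$ has no $(-2)$-curves, this line is spanned by a nef class, which is nonrigid. In particular, every K3 surface with trivial Picard group carries nonrigid irrational isotropic nef classes.
\end{remark}

\section{Degenerations produce nonrigidity}\label{sec:degenerations}

We return to an arbitrary hyperk\"ahler manifold $X$, now of dimension $2n$. Polarized degenerations will replace the Kummer surfaces of Section~\ref{sec:k3}. We use the following result of Li--Tosatti \cite[Theorem 1.1 and Section 2]{LT}.

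\begin{theorem}\label{thm:LT}
Let $(Y_t,h)_{t\in\Delta^*}$ be a smooth projective family of polarized Calabi--Yau manifolds over a punctured disc, with trivial relative canonical bundle. Assume that it extends to a proper flat family over the disc, with normal total space. Let $\ell$ be the dimension of its essential skeleton. After a finite base change, there is a holomorphic family of holomorphic volume forms $\Omega_t$ with
\[
\Bigl|\int_{Y_t}\Omega_t\wedge\overline{\Omega}_t\Bigr|\asymp\bigl|\log|t|\bigr|^{\ell}\qquad(t\to0).
\]
If $\ell>0$, then $\diam(Y_t,\CY(h))^2\asymp\bigl|\log|t|\bigr|$ as $t\to0$.
\end{theorem}

The construction in the next proof follows Soldatenkov \cite[Section 4]{Sold}, who realized nilpotent orbits with $q(v)>0$ by projective degenerations. Engel--Mauri \cite{EM} use the same families. We give the details because we also need $q(v)=0$.

\begin{proposition}\label{prop:degeneration}
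Let $e,v,h\in\Lambda$ be linearly independent and pairwise orthogonal, with $q(e)=0$, $q(v)\ge0$ and $q(h)>0$. Then $m(e\wedge v\wedge h)>0$.
\end{proposition}

\begin{proof}
We may replace $v$ and $h$ by nonzero multiples whenever convenient.

\paragraph{A complete polarized family.}
Choose $Y\in\fM$ whose period is very general among those orthogonal to $h$. It has Picard number one and is projective \cite{Huy}, so we may assume that $h$ is very ample on $Y$. Let $\mathcal D$ be the connected component of the period domain of $h^\perp$ that contains the period of $Y$. Let $\Gamma_h$ be a torsion-free subgroup of finite index in the stabilizer of $h$ and $\mathcal D$ in $\Gamma$. It acts freely on $\mathcal D$, and $\Gamma_h\backslash\mathcal D$ is a Zariski open subset of its Baily--Borel compactification.

The higher cohomology of $h$ vanishes, so every small deformation of $(Y,h)$ occurs in the Hilbert scheme of $Y$. Pass to a smooth open subset of a suitable component and then to a finite \'etale cover. We obtain a smooth projective family over a connected quasi-projective variety $S$, whose fibers lie in $\fM$ and whose monodromy lies in $\Gamma_h$. Its period map $S\to\Gamma_h\backslash\mathcal D$ is algebraic by Borel's theorem \cite{Borel72} and dominant by the local Torelli theorem. Replacing $S$ by a suitable subvariety, we may assume that it is a finite \'etale cover of a dense Zariski open set $S_0\subset\Gamma_h\backslash\mathcal D$.

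\paragraph{A nilpotent orbit.}
Choose $[\sigma]\in\mathcal D$ lying over $S_0$. The orthogonal complement of $\langle\re\sigma,\im\sigma,h\rangle$ is negative definite, so it does not contain $e$. We can thus normalize $q(\sigma,e)=1$. Put $\tau=q(\sigma,v)$. If $\tau$ were real, the nonzero vector $v-\tau e$ would lie in that complement, although its square is $q(v)\ge0$. Hence $\im\tau\ne0$. Changing the sign of $v$ if necessary, assume that $\im\tau>0$.

Define $Nx=q(x,e)v-q(x,v)e$. This operator is skew for $q$, it kills $h$, and $N^3=0$. For $z$ in the upper half-plane, put
\[
\sigma_z=\exp(zN)\sigma=\sigma+z(v-\tau e)-\tfrac12z^2q(v)e.
\]
With $\rho(y)=y\im\tau+\frac12y^2q(v)$, we have
\begin{equation}\label{eq:orbit}
\re\sigma_{iy}=\re\sigma+\rho(y)e,\qquad\im\sigma_{iy}=\im\sigma+y\bigl(v-(\re\tau)e\bigr).
\end{equation}
Since $q(\sigma_z)=0$ and $\exp((\re z)N)$ is a real isometry, it follows that
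\begin{equation}\label{eq:orbit-norm}
\tfrac12q(\sigma_z,\bar\sigma_z)=q(\re\sigma)+2\rho(\im z)>0.
\end{equation}
Thus $[\sigma_z]\in\mathcal D$. After multiplying $v$ by a positive integer, we have $\exp N\in\Gamma_h$. The orbit then defines a holomorphic map $\Delta^*\to\Gamma_h\backslash\mathcal D$ in the variable $t=\exp(2\pi iz)$, and its image meets $S_0$.

By Borel's extension theorem \cite{Borel72}, this map extends over $t=0$ to the Baily--Borel compactification. Hence a smaller punctured disc maps into $S_0$. After a finite base change, which amounts to multiplying $v$ again, the map lifts to $S$. The lift extends over $0$ to the normalization of the compactification in $S$. The induced map from the punctured disc to the Hilbert scheme is therefore meromorphic at $0$, and so it extends. After normalizing the total space, we obtain a family $(Y_t,h)$ as in Theorem~\ref{thm:LT}. On the universal cover of the punctured disc, its fibers have markings in $\fM$ with periods $[\sigma_z]$. The monodromy is $\exp N$, since $\Gamma_h$ acts freely on $\mathcal D$.

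\paragraph{Growth of the diameter.}
The classes $\sigma_z$ define a single-valued holomorphic family of symplectic forms on the $Y_t$. Their $n$th powers trivialize the relative canonical bundle. By the Fujiki relation and \eqref{eq:orbit-norm},
\[
\int_{Y_t}\sigma_z^n\wedge\bar\sigma_z^n\asymp\rho(\im z)^n\asymp\bigl|\log|t|\bigr|^{jn},\qquad j\in\{1,2\}.
\]
The ratio $\sigma_z^n/\Omega_t$ is a nowhere vanishing holomorphic function of $t\ne0$, and its modulus is comparable to $|\log|t||^{(jn-\ell)/2}$. Both this function and its reciprocal have removable singularities at $0$. Therefore $\ell=jn>0$.

Take $z=iy$ and let $y\to\infty$. Theorem~\ref{thm:LT} and Proposition~\ref{prop:m}(2) give $m(\xi_{Y_t}\wedge h)\ge cy$. On the other hand, \eqref{eq:orbit} gives
\[
\frac{\xi_{Y_t}}{y}=\frac{\re\sigma_{iy}}{q(\re\sigma)+2\rho(y)}\wedge\frac{\im\sigma_{iy}}{y}\longrightarrow\frac12\,e\wedge v.
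\]
Upper semicontinuity of $m$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hk}\textup{(b)}]
Suppose first that $W_\alpha=\Q e$ with $e\in\Lambda$. The quotient $e^\perp/e$ has two positive directions, so $e^\perp$ contains orthogonal integral vectors $v,h$ of positive square. If instead $\dim W_\alpha=2$, choose an integral basis $e,v$ of $W_\alpha$. The quotient $W_\alpha^\perp/W_\alpha$ has one positive direction, so there is an integral $h\in W_\alpha^\perp$ with $q(h)>0$.

In both cases, $e\wedge v\wedge h$ has the form $\alpha\wedge x\wedge y$. Proposition~\ref{prop:degeneration} and Lemma~\ref{lem:rate} show that $\alpha$ is nonrigid.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:NS}]
An isotropic subspace of the Lorentzian space $H^{1,1}(X,\R)$ has dimension at most one. If $\alpha\in\NS(X)_\R$, then $W_\alpha\subset\NS(X)_\Q$, so $W_\alpha$ is isotropic exactly when its dimension is one. Parts (a) and (b) of Theorem~\ref{thm:hk} give the first assertion. For the second, there are countably many rational isotropic subspaces, and the real span of each meets $H^{1,1}(X,\R)$ in at most a line. Now apply part (a).
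\end{proof}

\section{Hulls of dimension three}\label{sec:three}

\subsection{Dependence on the hull alone}

\begin{proposition}\label{prop:three}
Let $\alpha$ be a nef class on $X$ whose hull is isotropic of dimension three, and put $L=W_\alpha\cap\Lambda$. Then $\alpha$ is nonrigid if and only if $m(w_L)>0$.
\end{proposition}

\begin{proof}
If $m(w_L)>0$, then Lemma~\ref{lem:rate} applies. Suppose conversely that $\alpha$ is nonrigid. We will move suitable multiples of $\xi_{P_s}$ by elements of $\Gamma$ so that they converge to $w_L$. Extend a basis $e_1,e_2,e_3$ of $L$ to a rational frame $(e_j,f_j)$.

\paragraph{Short bases.}
The intersection $L_\R\cap H_X^\perp$ is an isotropic subspace of a Lorentzian space, so it equals $\R\alpha$. Thus $\pr_{H_X}$ identifies $L_\R/\R\alpha$ with $H_X$. No nonzero rational linear form on $L_\Q$ vanishes at $\alpha$. By Kronecker's theorem, $\pr_{H_X}$ embeds $L$ as a dense subgroup of $H_X$.

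A dense subgroup of a plane is generated by its elements in any neighborhood of $0$. For every $\varepsilon>0$, there are therefore three independent vectors $x\in L$ with $q(\pr_{H_X}x)<\varepsilon^2$. For $x\in L$ we have
\[
q(\pr_{P_s}x)=q(\pr_{H_X}x)+s^{-2}q(x,\alpha^*)^2.
\]
So, for large $s$, the Euclidean lattice $\pr_{P_s}L$ has three independent vectors of length less than $\varepsilon$. It then has a basis of vectors of length at most $C\varepsilon$, with $C$ universal. Hence there are $s_i\to\infty$ and $g_i\in GL(L)$ such that
\begin{equation}\label{eq:short}
q(\pr_{P_{s_i}}g_ie_j)\longrightarrow0\qquad(j=1,2,3).
\end{equation}

The frame embeds $GL(L_\Q)$ in $O(\Lambda_\Q)$, and a subgroup of finite index in $GL(L)$ is mapped into $\Gamma$. Multiplying each $g_i$ on the right by an element of a fixed finite subset of $GL(L)$ preserves \eqref{eq:short}. We may thus assume that $g_i\in\Gamma$.

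Put $Q_i=g_i^{-1}P_{s_i}$, and let $G^i$ be the Gram matrix of the vectors $\pr_{Q_i}e_j$. Then $G^i\to0$. Since $g_iw_L=\pm w_L$, equations \eqref{eq:rank-three} and \eqref{eq:pairing} give
\[
\sqrt{\det G^i}=|q(\xi_{P_{s_i}},w_L)|=c_0/s_i
\]
for a constant $c_0>0$.

\paragraph{Removing the unipotent part.}
Define vectors $f_l^i$ by
\[
2\pr_{Q_i}e_j-e_j=2\sum_lG^i_{jl}f^i_l.
\]
The vectors on the left are the images of the $e_j$ under an isometry, and their pairings with the $e_l$ are $2G^i_{jl}$. Hence $(e_j,f_j^i)$ is a real frame.

Let $\mathcal U$ be the group of isometries of $V$ that act trivially on $L_\R$ and on $L_\R^\perp/L_\R$. The orthogonal complements of the two frames are both identified with $L_\R^\perp/L_\R$. There is therefore $\nu_i\in\mathcal U$ with $\nu_if_j=f_j^i$ for all $j$. Taking the wedge product of the vectors $2\pr_{Q_i}e_j$, we find
\[
\frac{8c_0}{s_i}\,\xi_{Q_i}=\pm\,\nu_i\bigwedge_{j=1}^3\Bigl(e_j+2\sum_lG^i_{jl}f_l\Bigr).
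\]
The group $\mathcal U$ is unipotent and defined over $\Q$, so $\Gamma\cap\mathcal U$ is cocompact in it. After passing to a subsequence, there are $\gamma_i\in\Gamma\cap\mathcal U$ such that $\gamma_i\nu_i$ converges in $\mathcal U$. Since $\mathcal U$ fixes $w_L$ and $G^i\to0$, a suitable choice of signs gives
\[
\pm\frac{8c_0}{s_i}\,\gamma_ig_i^{-1}\xi_{P_{s_i}}\longrightarrow w_L.
\]
By Proposition~\ref{prop:m}(1) and Lemma~\ref{lem:rate},
\[
m(w_L)\ge8c_0\limsup_{i\to\infty}s_i^{-1}m(\xi_{P_{s_i}})>0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hk}\textup{(c)}]
A parallel transport operator defines a marking of the deformation that places it in $\fM$. The function $m$ depends only on $\fM$, so Proposition~\ref{prop:three} gives the same criterion for $\alpha$ and $\alpha'$. The finiteness of the set of orbits follows from Theorem~\ref{thm:reduction}.
\end{proof}

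\subsection{The Hodge lattice does not decide}

On a K3 surface, Theorem~\ref{thm:k3} shows that the rigidity of nef classes is preserved by integral Hodge isometries. This fails in every higher dimension. We use the isometry between a torus and its dual that appears in Namikawa's counterexample to the Hodge-theoretic Torelli problem \cite{Namikawa}.

\begin{proposition}\label{prop:kummer-n}
For every $n\ge2$, there are generalized Kummer manifolds $X,X'$ of dimension $2n$, isotropic nef classes $\alpha,\alpha'$ on them, and a Hodge isometry $H^2(X,\Z)\to H^2(X',\Z)$ sending $\alpha$ to $\alpha'$, such that $\alpha$ is nonrigid and $\alpha'$ is rigid.
\end{proposition}

\begin{proof}
Choose real numbers $c_2,c_3,c_4$ that are linearly independent over $\Q$. On $\T=\R^4/\Z^4$, put
\[
\theta=dx_1\wedge(c_2\,dx_2+c_3\,dx_3+c_4\,dx_4).
\]
Choose a translation-invariant complex structure, compatible with the orientation, for which $\theta$ is a semipositive $(1,1)$-form. Let $\sigma$ be a nonzero holomorphic two-form.

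The standard Hodge star is an isometry of $H^2(\T,\Z)$. Hence $*\sigma$ is the holomorphic two-form of a second complex structure on $\T$, and
\[
*\theta=c_2\,dx_{34}+c_3\,dx_{42}+c_4\,dx_{23}
\]
is a $(1,1)$-form of rank one for it. Choose the sign in $\theta'=\pm{*\theta}$ so that $\theta'$ is semipositive. The kernel of $\theta'$ is spanned by $(1,0,0,0)$ and $(0,c_2,c_3,c_4)$, and thus has dense image in $\T$.

Let $X,X'$ be the generalized Kummer manifolds of the two complex tori. They are resolutions of $B/S_{n+1}$, where $B\subset\T^{n+1}$ is the kernel of the sum map. Their Hodge lattices are $H^2(\T,\Z)\oplus\langle-2n-2\rangle$, with $x\in H^2(\T,\Z)$ corresponding to the class induced by $\sum_i\pr_i^*x$ \cite{Beauville}. The forms $\theta,\theta'$ define isotropic nef classes $\alpha,\alpha'$, and $(\pm*)\oplus\mathrm{id}$ is a Hodge isometry taking one to the other.

Plurisubharmonic functions are constant on the compact connected fibers of the resolution. Hence $\cP(\alpha)$ is in bijection with the set of $S_{n+1}$-invariant closed positive currents on $B$ in the class of $\Theta=\sum_i\pr_i^*\theta$. The same holds for $\alpha'$ and $\Theta'=\sum_i\pr_i^*\theta'$.

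For the first complex structure, $\ddc\cos(2\pi x_1)$ is a bounded multiple of $\theta$. The function $\varphi=\sum_i\pr_i^*\cos(2\pi x_1)$ is invariant and nonconstant on $B$, and $\Theta+\varepsilon\ddc\varphi\ge0$ for small $\varepsilon$. Thus $\alpha$ is nonrigid. For the second complex structure, the kernel foliation of $\Theta'$ has dense leaves in $B\simeq\T^n$. The class of $\Theta'$ is then rigid on $B$ by \cite[Proposition 1.2]{SSV}, and so $\alpha'$ is rigid.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BM} S.~Bando and T.~Mabuchi, \emph{Uniqueness of Einstein K\"ahler metrics modulo connected group actions}, Adv. Stud. Pure Math. \textbf{10} (1987), 11--40.

\bibitem{BHPV} W.~Barth, K.~Hulek, C.~Peters, and A.~Van de Ven, \emph{Compact complex surfaces}, 2nd ed., Springer, 2004.

\bibitem{Beauville} A.~Beauville, \emph{Vari\'et\'es k\"ahl\'eriennes dont la premi\`ere classe de Chern est nulle}, J. Differential Geom. \textbf{18} (1983), 755--782.

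\bibitem{Borel69} A.~Borel, \emph{Introduction aux groupes arithm\'etiques}, Hermann, 1969.

\bibitem{Borel72} A.~Borel, \emph{Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem}, J. Differential Geom. \textbf{6} (1972), 543--560.

\bibitem{Cantat} S.~Cantat, \emph{Dynamique des automorphismes des surfaces K3}, Acta Math. \textbf{187} (2001), 1--57.

\bibitem{Cheng} S.-Y.~Cheng, \emph{Eigenvalue comparison theorems and its geometric applications}, Math. Z. \textbf{143} (1975), 289--297.

\bibitem{CS} J.~H.~Conway and N.~J.~A.~Sloane, \emph{Sphere packings, lattices and groups}, 3rd ed., Springer, 1999.

\bibitem{DS} T.-C.~Dinh and N.~Sibony, \emph{Super-potentials for currents on compact K\"ahler manifolds and dynamics of automorphisms}, J. Algebraic Geom. \textbf{19} (2010), 473--529.

\bibitem{EM} P.~Engel and M.~Mauri, \emph{Hyperk\"ahler SYZ conjecture}, arXiv:2610.12277.

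\bibitem{FT} S.~Filip and V.~Tosatti, \emph{Canonical currents and heights for K3 surfaces}, Camb. J. Math. \textbf{11} (2023), 699--794.

\bibitem{FO} X.~Fu and Z.~Ouyang, \emph{Rigid and nonrigid isotropic nef classes on K3 surfaces}, arXiv:2609.33632.

\bibitem{Huy} D.~Huybrechts, \emph{Compact hyperk\"ahler manifolds: basic results}, Invent. Math. \textbf{135} (1999), 63--113; erratum, \textbf{152} (2003), 209--212.

\bibitem{HuyK3} D.~Huybrechts, \emph{Lectures on K3 surfaces}, Cambridge University Press, 2016.

\bibitem{KU} T.~Koike and T.~Uehara, \emph{A gluing construction of K3 surfaces}, arXiv:1903.01444.

\bibitem{Lequen} F.~Lequen, \emph{Presque toute surface K3 contient une infinit\'e d'hypersurfaces Levi-plates lin\'eaires}, arXiv:2109.08097.

\bibitem{LY} P.~Li and S.-T.~Yau, \emph{Estimates of eigenvalues of a compact Riemannian manifold}, Proc. Sympos. Pure Math. \textbf{36} (1980), 205--239.

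\bibitem{LT} Y.~Li and V.~Tosatti, \emph{Diameter bounds for degenerating Calabi--Yau metrics}, J. Differential Geom. \textbf{127} (2024); arXiv:2006.13068.

\bibitem{Markman} E.~Markman, \emph{A survey of Torelli and monodromy results for holomorphic-symplectic varieties}, in Complex and differential geometry, Springer Proc. Math. \textbf{8} (2011), 257--322.

\bibitem{Namikawa} Y.~Namikawa, \emph{Counter-example to global Torelli problem for irreducible symplectic manifolds}, Math. Ann. \textbf{324} (2002), 841--845.

\bibitem{OO} Y.~Odaka and Y.~Oshima, \emph{Collapsing K3 surfaces, tropical geometry and moduli compactifications of Satake, Morgan--Shalen type}, MSJ Memoirs \textbf{40}, 2021.

\bibitem{OpenAI} OpenAI, \emph{The strong hyperk\"ahler SYZ conjecture}, preprint, 2026, github.com/openai/math.

\bibitem{OT} Z.~Ouyang and G.~Tian, \emph{Compactification of metric moduli space of K3 surfaces}, preprint.

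\bibitem{SSV} N.~Sibony, A.~Soldatenkov, and M.~Verbitsky, \emph{Rigid currents on compact hyperk\"ahler manifolds}, arXiv:2303.11362.

\bibitem{Sold} A.~Soldatenkov, \emph{Limit mixed Hodge structures of hyperk\"ahler manifolds}, Mosc. Math. J. \textbf{20} (2020), 423--436.

\bibitem{SZ} S.~Sun and R.~Zhang, \emph{Collapsing geometry of hyperk\"ahler $4$-manifolds and applications}, Acta Math. \textbf{232} (2024), 325--424.

\bibitem{Tosatti} V.~Tosatti, \emph{Ricci-flat metrics on Calabi--Yau manifolds}, arXiv:2509.25607.

\bibitem{Ver} M.~Verbitsky, \emph{Mapping class group and a global Torelli theorem for hyperk\"ahler manifolds}, Duke Math. J. \textbf{162} (2013), 2929--2986; errata, \textbf{169} (2020), 1037--1038.

\bibitem{Yau} S.-T.~Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I}, Comm. Pure Appl. Math. \textbf{31} (1978), 339--411.

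\end{thebibliography}

\end{document}
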